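\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{mainthm}{Theorem~\ref{thrm:main}}
\newtheorem*{maincor}{Corollary~\ref{cor:examples}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\fff}{\mathsf{f}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Aut}{Aut}
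\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Branch groups and higher finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a finite perfect permutation group $A$ and an integer $m$ we associate a contracting, just infinite, regular branch group generated by $m+1$ copies of $A$. We prove that when $m$ is large compared to $n$, this group is of type $\FP_n(R)$ if and only if $H_i(A;R)=0$ for $1\le i\le n$, and we prove the corresponding statement for type $\F_n$. In particular there is a branch group of type $\F_4$, there are finitely presented branch groups of type $\FP_n(\Q)$ for every $n$, and every $n\ge2$ is the exact finiteness length of a finitely presented branch group over some finite field.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathcal T_d$ be the rooted $d$-ary tree. A level-transitive group $G\le\Aut(\mathcal T_d)$ is a \emph{branch group} if, for each level, the elements supported below single vertices of that level generate a subgroup of finite index. Branch groups account for one of the cases in the structure theory of just infinite groups \cite{Gri00}, and include the Grigorchuk group and many other well known self-similar groups \cite{BGS03}.

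Recall that a group is of \emph{type $\F_n$} if it has a classifying space with finite $n$-skeleton. It is of \emph{type $\FP_n(R)$} if the trivial module $R$ has a free resolution that is finitely generated in degrees at most $n$. For $n\ge2$, type $\F_n$ is equivalent to finite presentability together with type $\FP_n(\Z)$. The classical branch groups already fail to be of type $\F_2$ \cite{Bar03,BGH13}, and Grigorchuk asked whether a branch group can be finitely presented at all; see \cite{Gri00,BGS03}. Better finiteness properties have been obtained by leaving $\Aut(\mathcal T_d)$, either for an ascending HNN extension \cite{Gri98} or for the R\"over--Nekrashevych group $V_d(G)$ \cite{BM16,SZ21,BHM24}. For instance, Skipper and Zaremsky proved that $V_d(G)$ inherits type $\F_\infty$ from $G$. Their branch examples required a separate and much harder argument, because these groups are not finitely presented.

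In this paper we ask how good the finiteness properties of a branch group itself can be. Let $A$ be a finite perfect group acting faithfully and transitively, but not regularly, on a finite set $Y$. In Section~\ref{sec:groups} we define groups $G_m(A)$ of automorphisms of the $|Y|$-ary tree. They are contracting, just infinite, regular branch groups satisfying $G_m(A)=A\wr G_m(A)$. Our main result is the following.

\begin{mainthm}
For each $n\ge2$ there is a number $w_n$ such that the following hold for all $A$ and all $m\ge w_n$.
\begin{enumerate}
\item For any commutative Noetherian ring $R$, the group $G_m(A)$ is of type $\FP_n(R)$ if and only if $H_i(A;R)=0$ for $1\le i\le n$.
\item The group $G_m(A)$ is of type $\F_n$ if and only if $H_i(A;\Z)=0$ for $1\le i\le n$.
\end{enumerate}
\end{mainthm}

The condition on $A$ is necessary for every group $G$ with $G\cong A\wr G$ (Proposition~\ref{prop:obstruction}). So the theorem determines exactly which of these finiteness properties a solution of this equation can have. Choosing $A$ in various ways gives:

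\begin{maincor}
There are finitely presented, contracting, just infinite, regular branch groups with each of the following properties.
\begin{enumerate}
\item Type $\F_4$ but not type $\F_5$.
\item Type $\FP_n(\Q)$, for any given $n$.
\item Type $\FP_n(\Fp)$ but not type $\FP_{n+1}(\Fp)$ for some prime $p$, for any given $n\ge2$.
\end{enumerate}
\end{maincor}

To our knowledge no branch group of type $\F_3$, or even $\FP_3(\Q)$, was previously known. Part (3) is a counterpart, for branch groups, of the separation of simple groups by finiteness properties in \cite{SWZ19,LSW25}. We do not obtain type $\F_n$ unconditionally for $n\ge5$. For groups satisfying $G\cong A\wr G$, the theorem shows that this is equivalent to the existence of a non-trivial finite group whose integral homology vanishes in degrees $1$ through $n$, which as far as we know is open. Type $\FP_\infty(\Z)$ is impossible for any regular branch group with torsion in its branching subgroup (Proposition~\ref{prop:not_infty}).

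One of our conclusions conflicts with the literature. It is asserted in \cite{Bar03} that no finitely generated, contracting, self-similar regular branch group is finitely presented. Our groups satisfy these hypotheses, after replacing $Y$ by a power to get the contraction of word length required there. Hence that assertion cannot hold in the stated generality, although the classical examples are unaffected. For this reason we prove finite presentability separately, by a short direct argument.

The groups $G_m(A)$ are variations on those of P.~Neumann \cite{Neu86}. Their new feature is that any $m$ of the $m+1$ generating copies of $A$ generate a finite group, and that the relations among them are reproduced at every level of the tree. We study these finite subgroups through coset posets, as in the theory of higher generation \cite{AH93}, using a formalism modelled on the homology of FI-modules \cite{CE17}. The device of isolating one coordinate of a relation by commutators is familiar from presentations of direct powers and wreath products, as in \cite{GKKL08}.

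This paper is organized as follows. In Section~\ref{sec:groups} we introduce the groups and their finite parabolic subgroups, and in Section~\ref{sec:fp} we prove finite presentability. Section~\ref{sec:systems} develops general tools for coset posets, which we use in Section~\ref{sec:connectivity} to prove the main theorem. Section~\ref{sec:ex} contains examples and questions.

\section{The groups}\label{sec:groups}

\subsection{Self-similar and branch groups}

We identify the vertices of the tree with the words $Y^*$ in a finite alphabet $Y$. The \emph{state} $g|_v$ of $g\in\Aut(Y^*)$ at $v$ is defined by $g(vu)=g(v)g|_v(u)$, so $(gh)|_v=g|_{h(v)}h|_v$. The \emph{label} of $g$ at $v$ is the permutation of $Y$ induced by $g|_v$. Every assignment of labels comes from a unique automorphism.

We write $A\wr K=A\ltimes K^Y$, with the acting group on the left, and $k^{(y)}$ for the element of $K^Y$ with $k$ in coordinate $y$ and $1$ elsewhere. Taking states identifies $\Aut(Y^*)$ with $\mathrm{Sym}(Y)\wr\Aut(Y^*)$. A group $G\le\Aut(Y^*)$ is \emph{self-similar} if it contains all states of its elements. It is then \emph{contracting} if one finite set contains all sufficiently deep states of each element. It is \emph{regular branch} over a finite index subgroup $K$ if it is level-transitive and $K^Y\le K$. See \cite{Nek05,BGS03} for background.

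\begin{observation}\label{obs:normal}
Let $A$ be transitive on $Y$ and let $K$ be perfect. Any normal subgroup of $A\wr K$ that acts non-trivially on $Y$ contains $K^Y$.
\end{observation}

\begin{proof}
If $g$ moves $y$ then $[[g,k^{(y)}],l^{(y)}]=[k^{-1},l]^{(y)}$.
\end{proof}

\subsection{The construction}

Let $A$ be a finite perfect group acting faithfully and transitively on $Y$, with non-trivial point stabilizers. These stabilizers are not all equal, so we can fix letters $\sss,\fff\in Y$ with different stabilizers. Fix $m\ge3$ and put $T=\{0,\dots,m\}$. Define $s,f\colon\{1,\dots,m\}\to T$ by
\[
s(i)=f(i)=i-1\quad(i\ge2),\qquad s(1)=m,\qquad f(1)=0.
\]
Thus $s$ is an $m$-cycle and $f$ is injective.

\begin{definition}[The group $G_m(A)$]
For $a\in A$, let $a_0$ act as $a$ on the first letter, with trivial states. For $1\le i\le m$, let $a_i$ fix the first letter and have states
\[
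a_i|_\sss=a_{s(i)},\qquad a_i|_\fff=a_{f(i)},\qquad a_i|_y=1\quad(y\ne\sss,\fff).
\]
Each $A_i=\{a_i\mid a\in A\}$ is a copy of $A$. For $J\subseteq T$, the \emph{parabolic subgroup} $G_J$ is $\langle A_i\mid i\in J\rangle$. We set $G=G_m(A)=G_T$.
\end{definition}

Call $J$ \emph{rooted} if $0\in J$. In that case put $J_0=J\setminus\{0\}$ and $J'=s(J_0)\cup f(J_0)$, and set $J_y=J'$ for all $y\in Y$. If $J$ is unrooted, set $J_\sss=s(J)$, $J_\fff=f(J)$, and $J_y=\emptyset$ for the other letters. Iterating defines $J_v$ for all $v\in Y^*$. The set $J_v$ is monotone in $J$, we have $|J_v|\le|J|$, and states at $v$ of elements of $G_J$ lie in $G_{J_v}$. Call $v$ \emph{$J$-active} if $J_v$ is rooted.

For rooted $J\ne T$, let $r(J)$ be the largest $r$ with $\{0,\dots,r\}\subseteq J$. If $r(J)\ge1$ then $J'$ is rooted, $|J'|=|J|$ and $r(J')=r(J)-1$. If $r(J)=0$ then $J'$ is unrooted and $|J'|=|J|-1$.

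\begin{observation}\label{obs:rays}
Consider any ray from the root.
\begin{enumerate}
\item If $J\ne T$, the ray contains at most $|J|^2$ vertices that are $J$-active.
\item Compute the states of a word in the $a_i$ letter by letter. Then all but finitely many of its states along the ray are words with no letter from $A_0$.
\end{enumerate}
\end{observation}

\begin{proof}
A run of consecutive $J$-active vertices has length at most $|J|$ and is followed by a drop in $|J_v|$. For (2), each letter contributes at most one letter to the next state, and a letter from $A_0$ contributes none.
\end{proof}

\subsection{Parabolic subgroups}

\begin{lemma}[Rooted parabolics]\label{lem:rooted}
If $J$ is rooted then $G_J=A\wr G_{J'}$.
\end{lemma}

\begin{proof}
Only the inclusion $\supseteq$ needs proof. Choose $b\in A$ fixing $\sss$ and moving $\fff$. For $i\in J_0$ and $a,a'\in A$, the elements $a_i$ and $b_0a_i'b_0^{-1}$ can both have non-trivial states only at $\sss$. Their commutator is therefore $([a,a']_{s(i)})^{(\sss)}$. As $A$ is perfect, $G_J$ contains $A_{s(i)}^{(\sss)}$, and in the same way it contains $A_{f(i)}^{(\fff)}$. Now conjugate by $A_0$.
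\end{proof}

Let $J$ be unrooted and $1\le c\le m$. Put $J^c=f(s^{c-1}(J))$, which is rooted exactly when $c\in J$. Taking the state at $\sss^{c-1}\fff$ is a surjective homomorphism $\pi_c\colon G_J\to G_{J^c}$.

\begin{lemma}[Unrooted parabolics]\label{lem:unrooted}
Let $J$ be unrooted. The state at $\sss$ is an isomorphism $G_J\to G_{s(J)}$, and $\pi_c$ is an isomorphism for $c\notin J$. Moreover
\[
(\pi_c)_{c\in J}\colon G_J\longrightarrow\prod_{c\in J}G_{J^c}
\]
is an isomorphism. If $v$ is $J$-active and has no $J$-active proper prefix, then $|v|\equiv c\pmod m$ for some $c\in J$, and $J_v=J^c$ and $g|_v=\pi_c(g)$ for all $g\in G_J$.
\end{lemma}

\begin{proof}
The state at $\sss^m$ fixes each generator, so it is the identity map of $G_J$. This gives the first claim. On a parabolic subgroup involving neither $A_0$ nor $A_1$, the states at $\sss$ and $\fff$ agree. This gives the second claim and the last one. Since labels at inactive vertices are trivial, $(\pi_c)_{c\in J}$ is injective.

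For surjectivity, suppose inductively that $G_J$ maps onto $\prod_{b\in U}G_{J^b}$, and let $c\in J\setminus U$. If it does not map onto the product of this group with $G_{J^c}$, then by Goursat's lemma the two have a common simple quotient $L$, compatibly with the maps from $G_J$. All these groups are perfect, so $L$ is non-abelian and the first map factors through a single $G_{J^b}$. By Lemma~\ref{lem:rooted} and Observation~\ref{obs:normal}, it factors further through the action of $G_{J^b}$ on $Y$. Hence $A_c$ maps trivially to $L$. But $\pi_c(A_c)=A_0$ normally generates $G_{J^c}$, a contradiction.
\end{proof}

Let $J\ne T$ and let $v$ be $J$-active. The \emph{$J$-trace} of $v$ records, for each $J$-active proper prefix $u$ of $v$ in order, the residue of $|u|$ modulo $m$ and the letter following $u$ in $v$. It also records the residue of $|v|$.

\begin{corollary}\label{cor:portraits}
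For $J\ne T$, the group $G_J$ is finite and has a subnormal series with all factors isomorphic to $A$. It consists of all automorphisms whose labels are trivial at vertices that are not $J$-active, lie in $A$ at the $J$-active vertices, and there depend only on the $J$-trace.
\end{corollary}

\begin{proof}
Induct on $|J|$. For a given size, treat rooted sets first, using Lemma~\ref{lem:rooted} and induction on $r(J)$. Then treat unrooted sets using Lemma~\ref{lem:unrooted}.
\end{proof}

For $I\subseteq L\ne T$ we have $G_I\le G_L$, so the corollary implies the following.
\begin{equation}\label{eq:traces}
\parbox{0.82\textwidth}{Every $I$-active vertex is $L$-active. The $L$-trace of an $L$-active vertex determines whether it is $I$-active and, if so, its $I$-trace.}
\end{equation}

\begin{proposition}\label{prop:branch}
We have $G=A\wr G$. The group $G$ is regular branch over itself, just infinite and contracting.
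\end{proposition}

\begin{proof}
Since $T'=T$, the equality is Lemma~\ref{lem:rooted}. It implies that $G$ is level-transitive and regular branch over itself. A non-trivial normal subgroup acts non-trivially on some $Y^k$, so it contains the finite index subgroup $G^{Y^k}$ by Observation~\ref{obs:normal}. By Observation~\ref{obs:rays}(2) and compactness, all sufficiently deep states of a given element lie in the finite set $\bigcup_{J\ne T}G_J$.
\end{proof}

\section{Finite presentability}\label{sec:fp}

For $t\in T$, let $\hat t$ be the unique $i\ge1$ with $t\in\{s(i),f(i)\}$. We call $\hat t$ the \emph{parent} of $t$. Only $0$ and $m$ share a parent.

\begin{theorem}\label{thrm:fp}
If $H_2(A;\Z)=0$ then $G_m(A)$ is finitely presented for every $m\ge3$.
\end{theorem}

\begin{proof}
Let $P_J$ be the free product of the $A_i$ for $i\in J$, let $P=P_T$, and let $N_J=\ker(P_J\to G_J)$. Let $\Gamma$ be the quotient of $P$ by all the $N_J$ with $J\ne T$. It is finitely presented and contains the finite groups $G_J$. We will show that $\Gamma\to G$ is injective.

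The recursion defines $\psi\colon P\to A\wr P$. Elements of $N_J$ fix $Y$ and have their states in the groups $N_{J_y}$, so $\psi$ descends to $\Gamma\to A\wr\Gamma$. We first construct a left inverse of this map.

Put $\hat J=\{0\}\cup\{\hat t\mid t\in J\}$. Then $\hat J\ne T$ unless $J$ is one of $T$, $T\setminus\{0\}$, $T\setminus\{m\}$. When $\hat J\ne T$, Lemma~\ref{lem:rooted} gives $A\wr G_J\le G_{\hat J}\le\Gamma$, and these embeddings are compatible. As $m\ge3$, this applies whenever $|J|\le2$. The group $A\wr P$ is presented by its subgroups $A\wr A_t$ together with the commutation relations between different coordinates, and each such relation involves at most two indices. We therefore obtain $\phi\colon A\wr P\to\Gamma$, and $\phi\psi$ is the quotient map.

Let $M=\{p\in P\mid\phi(p^{(y)})=1\}$. This is a normal subgroup, independent of $y$, and it contains $N_J$ whenever $\hat J\ne T$. We claim that it also contains $N_U$ and $N_{f(U)}$, where $U=T\setminus\{0\}$ and so $f(U)=T\setminus\{m\}$.

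Let $r\in N_U$. Then $\psi(r)\in P^Y$ lies in $\ker\phi$, and taking its commutator with $p^{(y)}$ shows that $[r|_y,p]\in M$ for all $p\in P$. By Corollary~\ref{cor:portraits}, $H_2(G_U;\Z)=0$. Since $P_U$ is perfect, the five-term exact sequence gives $N_U=[N_U,P_U]$. Hence $r|_y\in M$ for all $r\in N_U$ and $y\in Y$. Taking $y=\sss$ gives $N_U\le M$.

Taking $y=\fff$ shows that $M$ contains the image of $N_U$ under the isomorphism $P_U\to P_{f(U)}$. The quotient of $N_{f(U)}$ by this image is
\[
\ker\pi_1=\prod_{c\ge2}G_{U^c}\le G_U.
\]
For $c\ge2$, the subgroup $\ker\pi_1\cap G_{\{1,c\}}$ has image in $G_{U^c}$ inducing all of $A$ on $Y$, by Lemma~\ref{lem:unrooted}. By Observation~\ref{obs:normal} and perfectness, its normal closure in $G_U$ contains the factor $G_{U^c}$. So $\ker\pi_1$ is normally generated by these subgroups. They are the images of the groups $N_{\{0,c-1\}}\le M$, and the claim follows.

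Thus $\phi$ descends to $A\wr\Gamma$, and $\psi\colon\Gamma\to A\wr\Gamma$ is injective. Suppose a word is trivial in $G$ but not in $\Gamma$. Then one of its first level states has the same property, and so we get a ray along which all its states have this property. By Observation~\ref{obs:rays}(2), one of these states lies in $P_U$, hence in $N_U$. This is a contradiction.
\end{proof}

For example, $\SL_2(8)$ has trivial Schur multiplier and acts on $9$ points. So $G_3(\SL_2(8))$ is a finitely presented branch group on the $9$-ary tree.

\section{Systems of groups}\label{sec:systems}

Fix $n\ge2$ and a commutative Noetherian ring $R$. Call a group \emph{acyclic} if its homology with coefficients in $R$ vanishes in degrees $1$ through $n$. Extensions of acyclic groups by acyclic groups are acyclic. In this section $T$ denotes an arbitrary finite set.

\subsection{Coset posets and resolutions}

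\begin{definition}[System, width]
A \emph{system} $\cG$ on $T$ is a family of groups $(G_I)_{I\subseteq T}$ with $G_I\le G_J$ whenever $I\subseteq J$. Let $\cC(J)$ be the poset of pairs $(I,gG_I)$ with $I\subsetneq J$ and $g\in G_J$, ordered by inclusion in both coordinates. Define the $RG_J$-modules
\[
O_i(J)=O_i(\cG,J)=\widetilde H_{i-1}(\cC(J);R).
\]
We say $\cG$ has \emph{width at most $w$ through degree $j$} if $O_i(J)=0$ whenever $i\le j$ and $|J|>w$.
\end{definition}

Note that $O_0(J)=0$ for $J\ne\emptyset$, and that $O_1(J)=0$ if $G_J$ is generated by the $G_I$ with $I\subsetneq J$.

A \emph{module} over $\cG$ is a family of $RG_I$-modules $M_I$ with compatible equivariant maps $M_I\to M_J$ for $I\subseteq J$. For $L\subseteq T$, let $P^L_I=RG_I$ if $L\subseteq I$, and $P^L_I=0$ otherwise. The module $P^L$ is projective, and we say that its generator has \emph{support} $L$. A \emph{resolution for $\cG$} is a resolution $F$ of the constant module $R$ by direct sums of modules $P^L$. Thus $F_I$ is a free $RG_I$-resolution of $R$, with basis the generators whose support lies in $I$.

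Let $M_J^<\le M_J$ be the submodule generated by the images of the $M_I$ with $I\subsetneq J$, and put $\tau_JM=M_J/M_J^<$. The functor $\tau_J$ is right exact, and $\tau_JF$ has as basis the generators with support exactly $J$.

\begin{lemma}\label{lem:resolutions}
\leavevmode
\begin{enumerate}
\item For any resolution $F$ we have $H_*(F_J^<)\cong H_*(\cC(J);R)$, and hence $H_*(\tau_JF)\cong O_*(J)$.
\item There is a resolution with a single generator in degree $0$, of support $\emptyset$, and with no generators of support $L$ in degrees at most $j$ whenever $O_i(L)=0$ for all $i\le j$. For each $L$ with $G_L$ finite, we can take finitely many generators of support $L$ in each degree.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use the double complex with terms $RG_J\otimes_{RG_{I_0}}F_{I_0}$, indexed by chains $I_0\subsetneq\dots\subsetneq I_p\subsetneq J$. Taking homology in the direction of $F$ gives the chain complex of $\cC(J)$. In the other direction, a generator of support $L\subsetneq J$ contributes the chains of the poset $\{I\mid L\subseteq I\subsetneq J\}$, which is a cone. So we get $F_J^<$.

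For (2), start with $F_0=P^\emptyset$. Given $F_{i-1}$, with module of (augmented) cycles $Z$, choose generators of support $L$ in degree $i$ so as to generate $\tau_LZ$. If $\tau_LF_{i-1}=0$ then $\tau_LZ\cong O_i(L)$, so none are needed when this vanishes. If $G_L$ is finite then, inductively, $Z_L$ is finitely generated.
\end{proof}

The isomorphisms in (1) are natural in the following sense. Let $\alpha$ be a monotone map taking proper subsets of $J$ to proper subsets of $J'$, and let $G_J\to G'_{J'}$ be a homomorphism taking each $G_I$ into $G'_{\alpha(I)}$. These data induce a map of posets. By projectivity they also induce compatible chain maps $F_I\to F'_{\alpha(I)}$, and the two maps agree on homology.

\begin{lemma}[Extensions]\label{lem:extension}
Let $N$ be normal in $G_T$, and put $N_I=N\cap G_I$ and $\bar G_I=G_I/N_I$. If $(N_I)$ and $(\bar G_I)$ have widths at most $w$ and $\bar w$ through degree $j$, then $\cG$ has width at most $w+\bar w$ through degree $j$.
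\end{lemma}

\begin{proof}
Choose resolutions $E$ for $(N_I)$ and $\bar F$ for $(\bar G_I)$ as in Lemma~\ref{lem:resolutions}(2). A summand $\bar P^L$ of $\bar F$, viewed as a module over $\cG$, is resolved by the complex equal to $RG_I\otimes_{RN_I}E_I$ for $I\supseteq L$ and to $0$ otherwise. In degrees at most $j$ its supports have size at most $|L|+w$. So if $|J|>w+\bar w$, the derived functors of $\tau_J$ vanish in degrees at most $j$ on each of $\bar F_0,\dots,\bar F_j$. By dimension shifting they vanish on $R$ in these degrees.
\end{proof}

\begin{lemma}[Quotients]\label{lem:quotient}
In the same notation, suppose that all $N_I$ are acyclic, that $j\le n$, and that $O_i(\cG,J)=0$ for $i<j$. Then the natural map identifies $O_j((\bar G_I),J)$ with the $N_J$-coinvariants of $O_j(\cG,J)$. In particular, if $J\ne\emptyset$ and all $G_I$ are acyclic, then the $G_J$-coinvariants of $O_j(\cG,J)$ are zero.
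\end{lemma}

\begin{proof}
Consider the pair consisting of the cone on $\cC(J)$ and its base. Its homology is $O_*(\cG,J)$, so its $N_J$-equivariant homology in degree $j$ is the stated module of coinvariants. The simplex stabilizers are conjugates of the $N_I$, which are acyclic. So this equivariant homology is also the homology of the quotient pair, which is the corresponding pair for $(\bar G_I)$. For the last claim take $N=G_T$: the coset poset of the trivial system has a least element.
\end{proof}

\subsection{Splitting}

\begin{lemma}[Products]\label{lem:product}
Let $j\ge2$, and let $\cH^a$ be finitely many systems on $T$, each of width at most $w$ through degree $j-1$. If $|J|>jw$, then $O_i(\prod_a\cH^a,J)=0$ for $i<j$, and the projections induce an isomorphism
\[
O_j\Big(\prod_a\cH^a,J\Big)\cong\bigoplus_aO_j(\cH^a,J).
\]
\end{lemma}

\begin{proof}
Choose resolutions $F^a$ as in Lemma~\ref{lem:resolutions}(2). Their tensor product $\hat F$ is a resolution for the product system, and the support of a tensor product of generators is the union of their supports. A generator of degree at most $j$ has support of size at most $jw$, unless it has one factor of degree $j$ and all others of degree $0$. So $\tau_J\hat F$ is zero below degree $j$, and in degree $j$ it is
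\[
\bigoplus_a\ \tau_JF^a_j\otimes\bigotimes_{b\ne a}RH^b_J .
\]
Since $j\ge2$, the boundaries from degree $j+1$ include those coming from $\tau_JF^a_{j+1}$, and also $\tau_JF^a_j$ tensored with the augmentation ideal of any other factor. Hence $H_j(\tau_J\hat F)$ is a quotient of $\bigoplus_aO_j(\cH^a,J)$. The projections, which apply the augmentation to the other factors, give an inverse to this quotient map.
\end{proof}

The next proposition is our main tool. It shows that if one extra index splits a system into a product, then relations that hold diagonally also hold in each factor separately. We write $I*$ for $I\cup\{*\}$.

\begin{proposition}[Splitting]\label{prop:split}
Let $2\le j\le n$, let $\cG$ be a system on $J\sqcup\{*\}$, and let $\cH^a$ be finitely many systems on $J$. Suppose that for all $I\subseteq J$ the group $G_I$ is acyclic, and that
\[
G_{I*}=Q\ltimes\prod_aH^a_I,\qquad G_I\le\prod_aH^a_I,
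\]
where $Q$ is a fixed group permuting the systems $\cH^a$. Suppose also that $(G_I)_{I\subseteq J}$ and the $\cH^a$ have width at most $w$ through degree $j-1$, and that $|J|>jw$. Then $O_i(J*)=0$ for $i<j$, and there is a $G_{J*}$-equivariant surjection
\[
\bigoplus_aO_j(\cH^a,J)\longrightarrow O_j(J*)
\]
whose kernel contains, for each $a$, the image of $O_j(J)\to O_j(\cH^a,J)$. If every projection $G_I\to H^a_I$ is surjective with acyclic kernel, then $O_j(J*)=0$.
\end{proposition}

\begin{proof}
The poset $\cC(\prod_a\cH^a,J)$ is the subposet of $\cC(J*)$ of pairs whose first coordinate contains $*$. If $F$ is a resolution for $\cG$, then $I\mapsto F_{I*}$ is a resolution for $(G_{I*})_{I\subseteq J}$. Applying $\tau_J$ to it leaves the generators of $F$ with support $J$ or $J*$, and those with support $J$ span a subcomplex. We get exact sequences
\[
\Ind O_i(J)\longrightarrow O_i\Big(\prod_a\cH^a,J\Big)\longrightarrow O_i(J*)\longrightarrow\Ind O_{i-1}(J),
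\]
where induction is from $G_J$ to $G_{J*}$. Lemma~\ref{lem:product} now gives the vanishing for $i<j$ and the surjection.

The kernel $M$ of the surjection contains the image $(z_a)_a$ of each $z\in O_j(J)$. Let $g=(g_a)_a\in G_J$. The element with $g_a$ in coordinate $a$ and $1$ elsewhere acts trivially on the other summands, so $M$ contains $(g_a-1)z_a$. This is the $a$-component of the image of $(g-1)z$, and such elements span $O_j(J)$ by Lemma~\ref{lem:quotient}. Hence $M$ contains the image of $O_j(J)$ in each summand. The last claim follows from Lemma~\ref{lem:quotient}.
\end{proof}

Define $b_1=1$ and $b_j=jb_{j-1}+1$. Suppose $\Omega$ is a set with equivalence relations $\sim$ and $\sim_p$, for $p$ in a finite set $\cP$, each having finitely many classes. For $\cE\subseteq\cP$, let $B_\cE$ be the group of functions $\Omega\to A$ that are constant on the classes of the common refinement of $\sim$ and the $\sim_p$ with $p\in\cE$. We call $(B_\cE)$ a \emph{Boolean system}.

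\begin{corollary}\label{cor:boolean}
If $A$ is perfect and acyclic, then every Boolean system has width at most $b_j$ through degree $j$, for $1\le j\le n$.
\end{corollary}

\begin{proof}
Since $A$ is perfect, commutators of functions supported on two sets generate the constant functions on their intersection. So $B_\cE$ is generated by the $B_{\{p\}}$ with $p\in\cE$ when $\cE\ne\emptyset$, and this is the case $j=1$. For the inductive step, let $|\cE|>b_j$ and apply Proposition~\ref{prop:split} with any $p\in\cE$ as $*$ and $Q=1$. The $\cH^a$ are the Boolean systems obtained by restriction to the classes of $\sim_p$. The restriction maps are surjective, and their kernels are powers of $A$.
\end{proof}

\section{Higher connectivity}\label{sec:connectivity}

We return to $G=G_m(A)$ and its system $\cG$ of parabolic subgroups on $T=\{0,\dots,m\}$. Assume in this section that $A$ is acyclic, so that $G_J$ is acyclic for $J\ne T$ by Corollary~\ref{cor:portraits}. Define
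\[
w_1=1,\qquad w_j=jw_{j-1}+2(jw_{j-1})^2b_j .
\]

\begin{proposition}\label{prop:width}
For $1\le j\le n$, the system $\cG$ has width at most $w_j$ through degree $j$.
\end{proposition}

The case $j=1$ holds because $G_J$ is generated by the $A_i$ with $i\in J$. So fix $2\le j\le n$, put $w=w_{j-1}$, and assume that $\cG$ has width at most $w$ through degree $j-1$. We must show that $O_j(J)=0$ when $|J|>w_j$. This is done in Lemmas~\ref{lem:rooted_vanish} and~\ref{lem:unrooted_vanish}.

\subsection{Rooted sets}

Suppose $0,1\in J$, so $|J'|=|J|$. For $y\in Y$, define
\[
\sigma_y\colon\cC(J)\to\cC(J'),\qquad(I,gG_I)\mapsto(I_x,\,g|_xG_{I_x}),\quad\text{where }x=g^{-1}(y).
\]
This is well defined: if $I$ is unrooted then $G_I$ fixes $Y$, and if $I$ is rooted then $I_x$ does not depend on $x$. It is clearly order preserving.

\begin{lemma}\label{lem:inject}
Let $J$ be rooted with $|J|>jw+1$. If $1\notin J$ then $O_j(J)=0$. If $1\in J$ then the $\sigma_y$ induce an injection $O_j(J)\to\bigoplus_yO_j(J')$.
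\end{lemma}

\begin{proof}
For $I\subseteq J_0$, put $H_I=G_{s(I)\cup f(I)}$. If $F$ is a resolution for $\cG$, then $I\mapsto F_{s(I)\cup f(I)}$ is a resolution for $\cH=(H_I)$, in which each support is replaced by its set of parents. So $\cH$ has width at most $w$ through degree $j-1$. By Lemma~\ref{lem:rooted}, Proposition~\ref{prop:split} applies with $*=0$, $Q=A$, and one copy of $\cH$ for each letter. It gives a surjection
\[
\bigoplus_yO_j(\cH,J_0)\longrightarrow O_j(J).
\]

The states at $\sss$ and $\fff$ map $G_I$ onto $G_{s(I)}$ and $G_{f(I)}$, with acyclic kernels by Lemma~\ref{lem:unrooted}. By Lemma~\ref{lem:quotient} they map $O_j(J_0)$ onto $O_j(s(J_0))$ and $O_j(f(J_0))$. The kernel of our surjection is a submodule, and $A$ permutes the summands transitively. So in every summand this kernel contains the $G_{J'}$-submodule $K$ generated by the images of $O_j(s(J_0))$ and $O_j(f(J_0))$.

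If $1\notin J$, then $O_j(\cH,J_0)=O_j(s(J_0))=K$ and we are done. If $1\in J$, the supports whose set of parents is $J_0$ are $J'$, $s(J_0)$ and $f(J_0)$. This gives an exact sequence
\[
\Ind O_j(s(J_0))\oplus\Ind O_j(f(J_0))\longrightarrow O_j(\cH,J_0)\longrightarrow O_j(J'),
\]
so $K$ is the kernel of the second map. On the subposet of $\cC(J)$ of pairs with rooted first coordinate, $\sigma_y$ is projection to coordinate $y$ followed by the map inducing this second map. Hence a class killed by all the $\sigma_y$ lifts to an element of $\bigoplus_yK$, and is zero.
\end{proof}

\begin{lemma}\label{lem:rooted_vanish}
If $J$ is rooted and $|J|>jw+1$, then $O_j(J)=0$.
\end{lemma}

\begin{proof}
For $J\ne T$ this follows from Lemma~\ref{lem:inject} by induction on $r(J)$. Now let $J=T=T'$, and suppose a cycle $z$ in $\cC(T)$ represents a non-zero class of $O_j(T)$. By Lemma~\ref{lem:inject} there is an infinite sequence $y_1y_2\cdots$ such that no $\sigma_{y_k}\cdots\sigma_{y_1}(z)$ is a boundary.

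The map $\sigma_{y_k}\cdots\sigma_{y_1}$ sends $(I,gG_I)$ to $(I_v,g|_vG_{I_v})$, where $v=g^{-1}(y_1\cdots y_k)$. Put $U=T\setminus\{0\}$. By Observation~\ref{obs:rays}, for large $k$ we have $I_v\subseteq U$ and $g|_v\in G_U$ for each of the finitely many vertices of $z$. The image of $z$ then lies in the cone below $(U,G_U)$, a contradiction.
\end{proof}

\subsection{Unrooted sets}

Fix an unrooted $J$. By Lemma~\ref{lem:unrooted} we have $G_J=\prod_{c\in J}G_{J^c}$. However, for $I\subsetneq J$ the subgroup $G_I$ is not the product of its projections, which is the larger group
\[
G_I^\sharp=\prod_{c\in J}G_{I^c}\le G_J .
\]
So no index of $J$ can play the role of $*$ in Proposition~\ref{prop:split}. We will adjoin an index that can, and then remove it using the following auxiliary groups.

Let $\cP$ be the set of two-element subsets of $J$. For $I\subseteq J$ and $\cE\subseteq\cP$, let $\Lambda_{I,\cE}$ be the set of automorphisms whose labels are trivial at vertices that are not $I$-active, lie in $A$ at the $I$-active vertices, and there depend only on the $I$-trace and the $(I\cup p)$-traces for $p\in\cE$.

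\begin{lemma}\label{lem:masks}
The $\Lambda_{I,\cE}$ form a system of groups on $J\sqcup\cP$, and the following hold.
\begin{enumerate}
\item $\Lambda_{I,\emptyset}=G_I$ and $\Lambda_{I,\cE}\le G_{I\cup\bigcup\cE}$.
\item $G_I^\sharp\le\Lambda_{I,\cP}$.
\item For fixed $I$, the system $\cE\mapsto\Lambda_{I,\cE}$ has width at most $|I|^2b_j$ through degree $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity and (1) follow from Corollary~\ref{cor:portraits} and \eqref{eq:traces}. To see that $\Lambda_{I,\cE}$ is a group, let $h$ be an element of it. Then $h$ only changes letters that follow $I$-active prefixes, and such changes do not affect $L_v$ for any $L\supseteq I$. Suppose two $I$-active vertices agree in all the relevant traces. By \eqref{eq:traces} their $I$-active prefixes correspond, and these also agree in all the relevant traces. So $h$ has equal labels at corresponding prefixes, and the images of the two vertices again agree. Thus the finite set $\Lambda_{I,\cE}$ is closed under products.

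For (2), let $g\in G_I^\sharp$. By Lemma~\ref{lem:unrooted} and Corollary~\ref{cor:portraits}, its labels are trivial off the $I$-active vertices. Its label at an $I$-active vertex depends only on the $I$-trace and on the residue $c\in J$ of the length of the first $J$-active prefix. This prefix is also the first $(I\cup p)$-active prefix whenever $c\in p$. So two vertices with different residues $c$ and $c'$ have different $(I\cup\{c,c'\})$-traces, as required.

For (3), let $\Omega_k$ be the set of $I$-active vertices with exactly $k$ proper prefixes that are $I$-active. The elements with trivial labels on $\Omega_0\cup\dots\cup\Omega_{k-1}$ form a normal subgroup. These subgroups give a normal series whose $k$th factor is a Boolean system on $\Omega_k$. There are at most $|I|^2$ factors by Observation~\ref{obs:rays}(1). Now apply Corollary~\ref{cor:boolean} and Lemma~\ref{lem:extension}.
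\end{proof}

\begin{lemma}\label{lem:unrooted_vanish}
If $J$ is unrooted and $|J|>w_j$, then $O_j(J)=0$.
\end{lemma}

\begin{proof}
Put $k=jw$ and $u=k^2b_j$, so that $|J|>k+2u$. Extend $(G_I)_{I\subseteq J}$ to a system on $J\sqcup\{*\}$ by setting $G_{I*}=G_I^\sharp$. Note that $G_{J*}=G_J$. Each system $I\mapsto G_{I^c}$ is a reindexed copy of part of $\cG$. Each projection $\pi_c\colon G_I\to G_{I^c}$ is surjective with acyclic kernel, by Lemma~\ref{lem:unrooted}. Hence Proposition~\ref{prop:split} gives $O_i(I*)=0$ for $i\le j$ and $|I|>k$.

Choose a resolution $F'$ for the extended system as in Lemma~\ref{lem:resolutions}(2). In degrees at most $j$, every support of the form $I*$ has $|I|\le k$. Let $F$ be the part of $F'$ with supports in $J$, and let $D=F_J^<$. Let $D'\supseteq D$ be the subcomplex of $F'_{J*}$ spanned by the generators whose support does not contain $J$. Then $H_{j-1}(D)=O_j(J)$. Applying Lemma~\ref{lem:resolutions}(1) to the resolution $I\mapsto F'_{I*}$, followed by Lemmas~\ref{lem:product} and~\ref{lem:rooted_vanish}, gives
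\[
H_{j-1}(D')\cong\bigoplus_{c\in J}O_j(J^c)=0 .
\]
It therefore suffices to construct a chain retraction $D'\to D$ in degrees at most $j$.

Extend $F$ to a resolution $E$ for the system $(\Lambda_{I,\cE})$ by adding generators whose supports meet $\cP$. By projectivity and Lemma~\ref{lem:masks}(1), the identity of $F$ extends to compatible equivariant chain maps
\[
\rho\colon E_{I,\cE}\to F_{I\cup\bigcup\cE}.
\]
For $|I|\le k$, let $\Theta_I\subseteq E_{I,\cP}$ be the subcomplex of $R\Lambda_{I,\cP}$-modules spanned by the generators whose support contains at most $u$ elements of $\cP$. These complexes increase with $I$, and $F_I\subseteq\Theta_I$. Since $|J|>k+2u$, we have $\rho(\Theta_I)\subseteq D$.

The quotient $E_{I,\cP}/\Theta_I$ is filtered by complexes induced from $\tau_\cE(E_{I,-})$ with $|\cE|>u$. By Lemma~\ref{lem:masks}(3) it has no homology in degrees at most $j$. So the augmented complex $\Theta_I$ is exact in degrees at most $j-1$. By Lemma~\ref{lem:masks}(2) it is a complex of $RG_I^\sharp$-modules.

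We can now define compatible $G_I^\sharp$-equivariant chain maps $\chi\colon F'_{I*}\to\Theta_I$, for $|I|\le k$ and in degrees at most $j$, by induction on the degree. On $F$ we take the inclusion. A generator $e$ of support $I*$ has positive degree, and we send it to an element of $\Theta_I$ with boundary $\chi(\partial e)$.

Finally, send each generator $e$ of $D'$ of degree at most $j$ to itself if $*$ is not in its support, and to $\rho\chi(e)$ otherwise. Extending $G_J$-linearly gives the required retraction.
\end{proof}

This completes the proof of Proposition~\ref{prop:width}.

\section{Finiteness properties and examples}\label{sec:ex}

\subsection{The main theorem}

We first record the necessary condition.

\begin{proposition}\label{prop:obstruction}
Let $A$ be a finite transitive permutation group, $R$ a commutative Noetherian ring, and $G$ a group with $G\cong A\wr G$. If $G$ is of type $\FP_n(R)$, then $H_i(A;R)=0$ for $1\le i\le n$.
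\end{proposition}

\begin{proof}
Fix $1\le i\le n$ and a letter $y$, and take coefficients in $R$. Let $\theta\colon H_i(A\wr G)\to H_i(G)$ be the transfer to the stabilizer of $y$, followed by projection to coordinate $y$. By the double coset formula, $\theta$ is the identity on classes coming from $G^{(y)}$. These classes map to zero in $H_i(A)$, and $A\wr G\to A$ splits. So the finitely generated module $H_i(G)\cong H_i(A\wr G)$ surjects onto $H_i(G)\oplus H_i(A)$. This forces $H_i(A)=0$.
\end{proof}

\begin{theorem}\label{thrm:main}
For each $n\ge2$ there is a number $w_n$ such that the following hold for all $A$ and all $m\ge w_n$.
\begin{enumerate}
\item For any commutative Noetherian ring $R$, the group $G_m(A)$ is of type $\FP_n(R)$ if and only if $H_i(A;R)=0$ for $1\le i\le n$.
\item The group $G_m(A)$ is of type $\F_n$ if and only if $H_i(A;\Z)=0$ for $1\le i\le n$.
\end{enumerate}
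\end{theorem}

\begin{proof}
Necessity follows from Propositions~\ref{prop:branch} and~\ref{prop:obstruction}. Conversely, suppose that $A$ is acyclic over $R$. Since $|T|>w_n$, Proposition~\ref{prop:width} gives $O_i(T)=0$ for $i\le n$. All proper parabolic subgroups are finite, so the resolution of Lemma~\ref{lem:resolutions}(2) has finitely many generators in degrees at most $n$. Its value at $T$ is a free $RG$-resolution of $R$, which proves (1). Together with Theorem~\ref{thrm:fp}, this proves (2).
\end{proof}

\subsection{Examples}

We use the following known computation.

\begin{cit}\cite{Mil00}\label{cit:milgram}
The Mathieu group $M_{23}$ satisfies $H_i(M_{23};\Z)=0$ for $1\le i\le4$.
\end{cit}

\begin{corollary}\label{cor:examples}
There are finitely presented, contracting, just infinite, regular branch groups with each of the following properties.
\begin{enumerate}
\item Type $\F_4$ but not type $\F_5$.
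\item Type $\FP_n(\Q)$, for any given $n$.
\item Type $\FP_n(\Fp)$ but not type $\FP_{n+1}(\Fp)$ for some prime $p$, for any given $n\ge2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case we choose $A$ with $H_1(A;\Z)=H_2(A;\Z)=0$, take $m$ large, and apply Proposition~\ref{prop:branch} and Theorems~\ref{thrm:fp} and~\ref{thrm:main}.

For (1), take $M_{23}$ acting on $23$ points. Its Sylow $7$-subgroup has order $7$, and the normalizer acts on it through a group of order $3$. So $H_5(M_{23};\Z)$ has $7$-torsion. For (2), take $\SL_2(8)$ acting on $9$ points.

For (3), put $N=n+1$ and choose a prime $q\ge5$ with $q\equiv1\pmod N$. The group $B=\SL_N(q)$ is perfect, has trivial Schur multiplier \cite{Ste81}, and has cyclic center $Z$ of order $N$. Choose a prime $p\equiv1\pmod N$ not dividing $|B|$, and a faithful character $\lambda\colon Z\to\Fp^\times$. Put $V_0=\Ind_Z^B\lambda$ and $V=V_0^{\oplus N}$, and let $A=V\rtimes B$ act affinely on $V$.

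The group $H_i(A;\Fp)$ is the space of $B$-coinvariants in $H_i(V;\Fp)$. The ring $H_*(V;\Fp)$ is the tensor product of an exterior algebra on $V$, in degree $1$, and a divided power algebra on $V$, in degree $2$. For $0<i<N$, the group $Z$ therefore acts on $H_i(V;\Fp)$ through characters $\lambda^k$ with $0<k<N$, and so $H_i(A;\Fp)=0$. On the other hand, $H_N(V;\Fp)$ contains $\bigwedge^NV$, which contains $V_0^{\otimes N}$. The latter is a sum of copies of $\Fp[B/Z]$, so $H_N(A;\Fp)\ne0$. At all other primes $A$ has the homology of $B$. Since $N\ge3$, we get $H_1(A;\Z)=H_2(A;\Z)=0$.
\end{proof}

\subsection{Questions}

Our examples cannot be improved to type $\F_\infty$, for a general reason.

\begin{proposition}\label{prop:not_infty}
Suppose $G\le\Aut(Y^*)$ has a subgroup $K$ that satisfies $K^Y\le K$ and contains an element of prime order $p$. Then $G$ is not of type $\FP_\infty(\Fp)$.
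\end{proposition}

\begin{proof}
Let $g\in K$ have order $p$. Let $\ell$ be the first level on which it acts non-trivially, say with $r$ cycles of length $p$. Let $g_i\in K$ be a copy of $g$ placed below a vertex of level $i$. Let $c_k\in H^{2r(p-1)}(G;\Fp)$ be the Chern class of this degree of the permutation representation on $Y^k$.

On $\langle g_i\rangle$ this representation is trivial for $k<i+\ell$. For $k=i+\ell$ its total Chern class is $(1-x^{p-1})^r$, where $x$ generates $H^2(\langle g_i\rangle;\Fp)$. So $c_k$ restricts to zero in the first case, and to a non-zero class in the second. Hence the $c_k$ with $k\ge\ell$ are linearly independent.
\end{proof}

In particular, for such groups the theorem of \cite{SZ21} that $V_d(G)$ inherits type $\F_\infty$ from $G$ never applies. The proposition says nothing about type $\F_n$ for a fixed $n$, or about rational coefficients.

\begin{question}
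Is there a branch group of type $\F_n$ for every $n$? Is there one of type $\FP_\infty(\Q)$?
\end{question}

The first answer is yes if, for every $n$, some non-trivial finite group $A$ has vanishing integral homology in degrees $1$ through $n$. Indeed, one can apply Theorem~\ref{thrm:main} to the non-regular permutation group $A\wr A$. Otherwise, Proposition~\ref{prop:obstruction} shows that one must look beyond groups that are isomorphic to their own wreath products.

\begin{thebibliography}{GKKL08}

\bibitem[AH93]{AH93} H.~Abels and S.~Holz, \emph{Higher generation by subgroups}, J. Algebra 160 (1993), 310--341.

\bibitem[Bar03]{Bar03} L.~Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra 268 (2003), 419--443.

\bibitem[BG\v S03]{BGS03} L.~Bartholdi, R.~Grigorchuk and Z.~\v Suni\'c, \emph{Branch groups}, Handbook of Algebra, vol.~3, North-Holland, 2003, 989--1112.

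\bibitem[BHM24]{BHM24} J.~Belk, J.~Hyde and F.~Matucci, \emph{Finite germ extensions}, arXiv:2407.03149.

\bibitem[BM16]{BM16} J.~Belk and F.~Matucci, \emph{R\"over's simple group is of type $F_\infty$}, Publ. Mat. 60 (2016), 501--524.

\bibitem[BGH13]{BGH13} M.~G.~Benli, R.~Grigorchuk and P.~de la Harpe, \emph{Amenable groups without finitely presented amenable covers}, Bull. Math. Sci. 3 (2013), 73--131.

\bibitem[CE17]{CE17} T.~Church and J.~Ellenberg, \emph{Homology of FI-modules}, Geom. Topol. 21 (2017), 2373--2418.

\bibitem[Gri98]{Gri98} R.~Grigorchuk, \emph{An example of a finitely presented amenable group not belonging to the class $EG$}, Sb. Math. 189 (1998), 75--95.

\bibitem[Gri00]{Gri00} R.~Grigorchuk, \emph{Just infinite branch groups}, New Horizons in Pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

\bibitem[GKKL08]{GKKL08} R.~Guralnick, W.~Kantor, M.~Kassabov and A.~Lubotzky, \emph{Presentations of finite simple groups: a quantitative approach}, J. Amer. Math. Soc. 21 (2008), 711--774.

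\bibitem[LSW25]{LSW25} C.~Llosa Isenrich, E.~Schesler and X.~Wu, \emph{Infinitely presented simple groups separated by homological finiteness properties}, arXiv:2510.01952.

\bibitem[Mil00]{Mil00} R.~J.~Milgram, \emph{The cohomology of the Mathieu group $M_{23}$}, J. Group Theory 3 (2000), 7--26.

\bibitem[Nek05]{Nek05} V.~Nekrashevych, \emph{Self-similar groups}, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.

\bibitem[Neu86]{Neu86} P.~M.~Neumann, \emph{Some questions of Edjvet and Pride about infinite groups}, Illinois J. Math. 30 (1986), 301--316.

\bibitem[SWZ19]{SWZ19} R.~Skipper, S.~Witzel and M.~C.~B.~Zaremsky, \emph{Simple groups separated by finiteness properties}, Invent. Math. 215 (2019), 713--740.

\bibitem[SZ21]{SZ21} R.~Skipper and M.~C.~B.~Zaremsky, \emph{Almost-automorphisms of trees, cloning systems and finiteness properties}, J. Topol. Anal. 13 (2021), 101--146.

\bibitem[Ste81]{Ste81} R.~Steinberg, \emph{Generators, relations and coverings of algebraic groups, II}, J. Algebra 71 (1981), 527--543.

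\end{thebibliography}

\end{document}
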